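\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\Ss}{\mathbf S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\de}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Critical capacitors in an end of nonzero mass]{Existence, uniqueness and minimality of the foliation by critical capacitors in an end of nonzero mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
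We foliate every asymptotically flat end of nonzero ADM mass, in every dimension $n\ge3$, by boundaries of critical capacitors, that is, of sets whose equilibrium potential has constant normal derivative. Every connected critical capacitor containing a fixed compact set is bounded by a leaf; no stability or closeness to a sphere is assumed. If the mass is positive, each large leaf bounds the unique set of least capacity among all sets of its volume. We impose no sign condition on the scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

Much of the geometry of an asymptotically flat end can be read off from a distinguished family of large spheres. The model is the foliation by constant mean curvature spheres, found by Huisken and Yau \cite{HY} and by Ye \cite{Ye} for ends close to Schwarzschild. It was later constructed under weaker asymptotic assumptions \cite{N,EK}. For positive mass its leaves are known, in various degrees of generality, to be unique among stable spheres \cite{QT,EK} and to be isoperimetric \cite{EM,CESY,Yu}.

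We carry out the same program for the Newton capacity. Let $(M,g)$ be a smooth, complete, connected manifold of dimension $n\ge3$ with one end, and let $\omega$ be the area of the unit sphere in $\R^n$. For compact $K\subset M$ put
\[
\cC(K)=\inf\Big\{\int_M|\n u|^2dV:\ u\in C_c^\infty(M),\ u\ge1\text{ near }K\Big\},\qquad \Capa(K)=\frac{\cC(K)}{(n-2)\omega}.
\]
A compact domain $K$ with smooth boundary is a \emph{critical capacitor} if, for some constant $\Lambda>0$, one can solve
\begin{equation}\label{odp}
\Delta_gu=0\ \text{ in }M\setminus K,\qquad u=1\text{ and }|\n u|=\Lambda\ \text{ on }\de K,\qquad u\to0\ \text{ at infinity}.
\end{equation}
This is the Euler--Lagrange equation of $\Capa$ under a volume constraint. In $\R^n$ its only solutions are balls \cite{Re}.

Suppose that the end has coordinates $x$ in which $g=\delta+h$, where
\begin{equation}\label{decay}
|\de^jh|=O(|x|^{-\tau-j}),\qquad j=0,1,2,
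\end{equation}
for some $\tau>0$. Let $M_r$ be the compact region bounded by $\{|x|=r\}$. We consider two hypotheses.
\begin{itemize}
\item[(A)] $\tau>(n-2)/2$, the scalar curvature $R_g$ is integrable, and the ADM mass
\[
m=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{|x|=r}(\de_ih_{ij}-\de_jh_{ii})\frac{x^j}{r}
\]
is not zero.
\item[(B)] $\de^j(h-\sigma|x|^{-\tau}\delta)=o(|x|^{-\tau-j})$ for $j=0,1,2$ and some constant $\sigma\ne0$.
\end{itemize}
Throughout, $\alpha>0$ is a fixed small H\"older exponent.

\begin{thm}\label{T1}
Assume {\rm(A)} or {\rm(B)}. There is a smooth family of critical capacitors $K_\rho$, $\rho>\rho_0$, whose boundaries foliate the complement of a compact set. They have the form
\[
\de K_\rho=\{z(\rho)+\rho(1+w_\rho(\theta))\theta:\ |\theta|=1\},\qquad z(\rho)=o(\rho),\quad\|w_\rho\|_{C^{2,\alpha}}=O(\rho^{-\tau}).
\]
Their Neumann constants $(n-2)\rho^{-1}(1+O(\rho^{-\tau}))$ are strictly decreasing in $\rho$.
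\end{thm}

\begin{thm}\label{T2}
Assume {\rm(A)}. There is $r_0$ such that every connected critical capacitor containing $M_{r_0}$ is one of the $K_\rho$.
\end{thm}

\begin{thm}\label{T3}
Assume {\rm(A)} and $m>0$, and let $\rho$ be large. Every compact $K\subset M$ with $|K|=|K_\rho|$ satisfies $\Capa(K)\ge\Capa(K_\rho)$. Equality holds only if $K$ is the union of $K_\rho$ and a set of capacity zero. Moreover,
\begin{equation}\label{profile}
\Capa(K_\rho)=\Big(\frac{n|K_\rho|}{\omega}\Big)^{\frac{n-2}n}-\frac{n-1}2\,m+o(1).
\end{equation}
\end{thm}

The closest earlier work is that of Fall, Minlend and Ratzkin \cite{FMR}. They construct a foliation when $h=\sigma|x|^{1-n}\delta+O(|x|^{-n})$, with four derivatives, and do not discuss uniqueness or minimality. Their metrics have zero mass, so Schwarzschild is not among them. For $\sigma\neq0$ they satisfy (B) with $\tau=n-1$, and we recover the theorem of \cite{FMR} by relabelling the leaves according to their Neumann constants. The condition $\sigma\ne0$ is not stated in \cite{FMR}, but the proof there inverts a multiple of $\sigma$. Remark \ref{sigma0} shows that Theorem \ref{T1} can fail without it.

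Jauregui \cite{J} proposed, in dimension three, that these ``Bernoulli surfaces'' and the isocapacitary regions should behave like their constant mean curvature counterparts. He also defined a mass through the deficit in \eqref{profile}. For three-manifolds of nonnegative scalar curvature, its equality with $m$ was obtained in \cite{J} for harmonically flat ends and in \cite{BFM} for general asymptotics. Theorem \ref{T3} gives this equality whenever $m>0$, and identifies the optimal sets. It fails for $m<0$ by Remark \ref{neg}. We do not classify critical capacitors that are disconnected or that fail to contain $M_{r_0}$.

Several of our tools come from earlier work. The finite dimensional reduction follows \cite{Ye,FMR}, and expressing the reduced functional through scalar curvature is an idea of \cite{BE,EK}. The combination of a $P$-function, the Pohozaev identity and a mean curvature bound comes from the Euclidean symmetry proofs in \cite{GS,P}; see also \cite{AM}. Centering by a flux identity goes back to \cite{HY,QT}, and centering by comparison of energies to \cite{EM}. The second variation and weighted asymmetry in our appendix are those of \cite{DMM}.

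The paper is organized as follows. Section \ref{s2} moves the problem to a fixed domain. Section \ref{s3} contains the key computation: the first variation of the problem in the metric is the integral of the linearized scalar curvature against an explicit $C^{1,1}$ function. The linear and nonlinear analysis occupy Sections \ref{s4} and \ref{s5}. We prove Theorem \ref{T1} in Section \ref{s6}, where we also locate the center of the foliation. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{s7} and \ref{s8}. Appendix \ref{app} proves a local minimality inequality for arbitrary measurable competitors.

\section{Reformulation of the problem}\label{s2}

Let $\B$ and $\Ss$ be the unit ball and sphere. After multiplying $h$ by a cutoff function, we regard $\delta+h$ as a smooth metric on $\R^n$ that agrees with $g$ for large $|x|$. Dividing lengths by $\rho\ge1$ turns it into $\delta+h_\rho$, where $h_\rho(x)=h(\rho x)$ and
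\begin{equation}\label{hrho}
|\de^jh_\rho(x)|\le C\rho^j(1+\rho|x|)^{-\tau-j},\qquad j\le2 .
\end{equation}
For $|a|\le1/2$ and small $w\in C^{1,\alpha}(\Ss)$, consider the region bounded by
\begin{equation}\label{graph}
\{\rho(a+(1+w(\theta))\theta):\theta\in\Ss\}.
\end{equation}
In the variable $y=x/\rho-a$ the rescaled metric is $\delta+k_{a,\rho}$, with $k_{a,\rho}(y)=h_\rho(a+y)$. Set
\[
\|k\|_j=\sup_{|y|\ge3/4}|k|+\|k\|_{C^j(3/4\le|y|\le2)} .
\]
Then
\begin{equation}\label{kbound}
\|k_{a,\rho}\|_2+\|\de_ak_{a,\rho}\|_1+\|\rho\de_\rho k_{a,\rho}\|_1\le C\rho^{-\tau}.
\end{equation}

For small $w$ and $k$, let $u$ be the potential, in the metric $\delta+k$, of the region bounded by $\{(1+w)\theta\}$. Define
\[
\cN(w,k)(\theta)=|\n u|^2_{\delta+k}\big((1+w(\theta))\theta\big).
\]
The hypersurface \eqref{graph} bounds a critical capacitor exactly when $\cN(w,k_{a,\rho})$ is constant.

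To work on a fixed domain, let $\Psi_w(y)=(1+\eta_0(|y|)w(y/|y|))y$, where the cutoff $\eta_0$ equals $1$ near $1$ and vanishes beyond $3/2$. Then $\cN(w,k)=\mathcal P(\Psi_w^*(\delta+k))$, where $\mathcal P(\gamma)$ is the boundary value of $|\n u|_\gamma^2$ for the $\gamma$-potential of $\B$. By the Lax--Milgram lemma and boundary Schauder estimates, $\mathcal P$ is a smooth map from a neighborhood of $\delta$ in $L^\infty(\R^n\setminus\B)\cap C^{0,\alpha}(1\le|y|\le3/2)$ to $C^{0,\alpha}(\Ss)$.

\section{Preliminary computations}\label{s3}

\subsection{Notation}
Put $U=\min(1,|y|^{2-n})$ and $c_n=(n-2)\omega$, the energy of $U$. We write $B_r(a)$ for Euclidean balls, $\dot H^1$ for the completion of $C_c^\infty$ in the Dirichlet norm, and $\nu$ for the unit normal pointing out of $K$. Let $\mathcal V$ be the span of $1,\theta_1,\dots,\theta_n$ on $\Ss$. In arguments with sequences we omit the index and pass freely to subsequences.

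If continuous maps of $\R^N$ converge uniformly near a nondegenerate zero of their smooth limit, then they have zeros converging to it. We call this the \emph{degree argument}. We also use that, for $\theta_0=-a/|a|$ (arbitrary if $a=0$),
\begin{equation}\label{ray}
|a+r\theta|\ge|\theta-\theta_0|/4\qquad(r\ge1/2,\ \theta\in\Ss).
\end{equation}

\subsection{The stress tensor}
Given a smooth domain $K$ with potential $u$, and a constant $\Lambda$, define
\[
T=du\otimes du-\tfrac12|\n u|^2g\ \text{ outside }K,\qquad T=\tfrac12\Lambda^2g\ \text{ in }K.
\]
This tensor is divergence free on each side of $\de K$. Let $X=O(|x|)$ be a vector field with $\mathcal L_Xg$ bounded. Since $\n u\in L^2$, the divergence theorem gives
\begin{equation}\label{stress}
\int\langle T,\mathcal L_Xg\rangle\,dV=\int_{\de K}(\Lambda^2-|\n u|^2)\langle X,\nu\rangle\,dA .
\end{equation}
Let $T_0$ be the tensor $T$ of $\B\subset\R^n$ with $\Lambda=n-2$, and define
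\[
F_\rho(a)=\int_{\R^n}T_0(y):h_\rho(a+y)\,dy,\qquad a\in\R^n .
\]

\subsection{The role of the mass}
Put $\cR=\de_i\de_jh_{ij}-\Delta\tr h$ and
\[
f(y)=\begin{cases}n-1-(n-2)|y|^2,&|y|\le1,\\ |y|^{4-2n},&|y|\ge1.\end{cases}
\]
The function $f$ is of class $C^{1,1}$ and strictly decreasing in $|y|$. Its only critical point is $0$.

\begin{lem}\label{mass}
Assume {\rm(A)}. Then
\begin{equation}\label{Ff}
F_\rho(a)=\frac{n-2}{4(n-1)}\,\rho^{2-n}\int_{\R^n}f(x/\rho-a)\,\cR(x)\,dx .
\end{equation}
As $\rho\to\infty$, $\rho^{n-2}F_\rho\to\frac12c_nmf$ uniformly on $\R^n$, together with first derivatives. On $\{|a|\le1/2\}$ the second derivatives also converge uniformly, and $\rho\de_\rho(\rho^{n-2}\n F_\rho)\to0$ uniformly.
\end{lem}

\begin{proof}
Direct differentiation gives $T_0=\frac{n-2}{4(n-1)}(\n^2f-\Delta f\,\delta)$ on both sides of $\Ss$. Since $f\in C^{1,1}$, two integrations by parts give \eqref{Ff}.

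We have $\cR=R_g+O(|x|^{-2-2\tau})$, so $\cR\in L^1$. The divergence theorem gives $\int\cR=2(n-1)\omega m$. The functions $f$ and $\n f$ are bounded and uniformly continuous, while $\n^2f$ is bounded and constant in $\B$. Also $|\n^2f(y-a)||y|\le C\min(1,|y|)$ for $|a|\le1/2$. The assertions follow by dominated convergence.
\end{proof}

\section{Linear analysis of the normal derivative}\label{s4}

Let $\lambda'(k)=\frac n\omega\int_\Ss D_k\cN(0,0)[k]\,\theta\,d\theta\in\R^n$. This linear map is bounded with respect to $\|\cdot\|_1$.

\begin{lem}\label{lin}
The operator $D_w\cN(0,0)$ is an isomorphism from $C^{1,\alpha}\cap\mathcal V^\perp$ to $C^{0,\alpha}\cap\mathcal V^\perp$. If $k$ is smooth on $\R^n$ and $k,\de k$ are bounded, then
\begin{equation}\label{lprime}
\lambda'(k)_i=-\frac n\omega\int T_0:\de_ik .
\end{equation}
In particular $\lambda'(k_{a,\rho})=-\frac n\omega\n F_\rho(a)$.
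\end{lem}

\begin{proof}
Let $w$ be a spherical harmonic of degree $l$. The first variation of the potential is $(n-2)w|y|^{2-n-l}$, so that of $|\n u|$ on the moving boundary is
\[
(n-2)\big((n-2+l)-(n-1)\big)w=(n-2)(l-1)w .
\]
Thus $D_w\cN(0,0)=2(n-2)^2(\mathcal D-1)$, where $\mathcal D$ is the Dirichlet-to-Neumann operator of $\B$; compare \cite{FMR}. The first claim follows from Schauder theory for the Robin problem.

For the second, apply \eqref{stress} with $K=\B$, $g=\delta+tk$, $\Lambda=n-2$ and $X=\de_i$. Then divide by $t$ and let $t\to0$.
\end{proof}

\section{Solving the nonlinear problem}\label{s5}

\begin{lem}\label{LS}
If $\|k\|_2$ is small, there is exactly one $(w,\Lambda,\lambda)$ in a fixed neighborhood of $(0,n-2,0)$ in $(C^{1,\alpha}\cap\mathcal V^\perp)\times\R\times\R^n$ such that
\begin{equation}\label{red}
\cN(w,k)=\Lambda^2+\lambda\cdot\theta .
\end{equation}
It is a $C^1$ function of $k$. Its derivative in a direction $\dot k$ satisfies
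\begin{equation}\label{dot}
\|\dot w\|_{C^{1,\alpha}}+|\dot\Lambda|\le C\|\dot k\|_1,\qquad|\dot\lambda-\lambda'(\dot k)|\le C\|k\|_2^{1-\alpha}\|\dot k\|_1 .
\end{equation}
\end{lem}

\begin{proof}
For $k\in C^2$ the map $(w,k)\mapsto\Psi_w^*(\delta+k)$ is $C^1$ with values in $C^{0,\alpha}$. By Lemma \ref{lin} the implicit function theorem applies, and it gives $\|w\|_{C^{1,\alpha}}\le C\|k\|_2$. Hence $\|D_w\cN(w,k)-D_w\cN(0,0)\|\le C\|k\|_2$.

Interpolation between $C^0$ and $C^1$ gives $\|\Psi_w^*\dot k-\dot k\|_{C^{0,\alpha}}\le C\|w\|_{C^{1,\alpha}}^{1-\alpha}\|\dot k\|_1$. Therefore
\[
\|D_k\cN(w,k)[\dot k]-D_k\cN(0,0)[\dot k]\|_{C^{0,\alpha}}\le C\|k\|_2^{1-\alpha}\|\dot k\|_1 .
\]
Differentiating \eqref{red} and projecting onto $\mathcal V^\perp$ and $\mathcal V$ proves \eqref{dot}.
\end{proof}

Take $k=k_{a,\rho}$. We denote the resulting region by $K_{a,\rho}$ and the multiplier by $\lambda(a,\rho)$. By \eqref{kbound} and \eqref{dot}, the quantities $w$ and $\Lambda-(n-2)$ and their derivatives $\de_a$, $\rho\de_\rho$ are $O(\rho^{-\tau})$. Likewise $\lambda-\lambda'(k_{a,\rho})$ and the same derivatives of it are $O(\rho^{-\tau(2-\alpha)})$.

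Rotating $k$ rotates $w$, and the derivative of $k_{a,\rho}$ along a rotation is $O(\rho^{-\tau})$ in $\|\cdot\|_1$. So \eqref{dot} bounds the derivatives of $w$ along all rotations, which gives
\begin{equation}\label{C2}
\|w\|_{C^{2,\alpha}}\le C\rho^{-\tau}.
\end{equation}
The value of $\cN$ does not depend on how the parameterization of the boundary is extended to the exterior. Locally in the parameters, we may choose an extension that is independent of them outside a compact set. Since $g$ is smooth, $\cN$ is then smooth in $w$, $a$, $\rho$ and the rotation. Consequently $w$ is smooth in $(\theta,a,\rho)$.

\begin{prop}\label{zero}
Assume {\rm(A)} or {\rm(B)}. For large $\rho$ the map $\lambda(\cdot,\rho)$ has exactly one zero $a(\rho)$ in a fixed ball about $0$. Under {\rm(A)} this ball may be taken to be $\{|a|\le1/2\}$. The zero is smooth in $\rho$, and $|a(\rho)|+\rho|a'(\rho)|\to0$.
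\end{prop}

\begin{proof}
Put $s=n-2$ in case (A) and $s=\tau$ in case (B). We take $\alpha$ so small that $\tau(2-\alpha)>s$. It suffices to show that
\[
\rho^s\lambda(\cdot,\rho)\to\lambda_\infty\ \text{ in }C^1,\qquad\rho\de_\rho(\rho^s\lambda)\to0,
\]
where $\lambda_\infty(0)=0$ and $D\lambda_\infty(0)$ is invertible. By the choice of $\alpha$ we may replace $\lambda$ with $\lambda'(k_{a,\rho})$.

In case (A), Lemmas \ref{mass} and \ref{lin} give these limits with the linear map
\begin{equation}\label{linf}
\lambda_\infty(a)=n(n-2)^2m\,a .
\end{equation}

In case (B) they hold with $\lambda_\infty(a)=\sigma\lambda'(|a+y|^{-\tau}\delta)$. Let $p$ be smooth, radial and equal to $|x|^{-\tau}$ for $|x|\ge1/4$. By \eqref{lprime}, $\lambda_\infty=-\frac{n\sigma}\omega\n F$, where $F(a)=\int\tr T_0(y)\,p(a+y)\,dy$ is radial. We compute
\begin{align*}
\Delta F(0)&=\frac{n(n-2)^2}2\int_\Ss\de_rp-\frac{(n-2)^3}2\int_{|y|>1}|y|^{2-2n}\Delta p\\
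&=-\omega(n-1)(n-2)^2\frac{\tau(\tau+2)}{n+\tau}\ne0 .
\end{align*}
Thus $\lambda_\infty(0)=0$, and $D\lambda_\infty(0)$ is a nonzero multiple of the identity.
\end{proof}

\begin{rmk}\label{sigma0}
The tensor $h=(\de_1|x|^{1-n})\delta$ satisfies the assumptions of \cite{FMR} with $\sigma=0$. Here $\rho^n\lambda(a,\rho)\to\de_1\lambda_\infty(a)$, where $\lambda_\infty$ is the map of case (B) with $\sigma=1$ and $\tau=n-1$. This limit is nonzero at $a=0$. So there are no large critical capacitors of the form \eqref{graph} with $a\to0$ and $w\to0$ in $C^{1,\alpha}$. (A small change of $a$ and $\rho$ would arrange $w\perp\mathcal V$.)
\end{rmk}

\section{Foliation by boundaries of critical capacitors}\label{s6}

\begin{proof}[Proof of Theorem \ref{T1}]
Set $K_\rho=K_{a(\rho),\rho}$ and $z(\rho)=\rho a(\rho)$. By \eqref{red} this is a critical capacitor with Neumann constant $\Lambda/\rho$. Since $\rho\,d\Lambda/d\rho\to0$, that constant is strictly decreasing.

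The $\rho$-derivative of $z+\rho(1+w)\theta$ is $\theta+o(1)$, so the normal velocity of $\de K_\rho$ is positive. Hence the $K_\rho$ increase strictly. They exhaust $M$, and their boundaries form a smooth foliation. The estimate of $w_\rho$ is \eqref{C2}.
\end{proof}

As in \cite{HY}, the leaves detect the center of mass under the Regge--Teitelboim conditions. A superscript $o$ denotes the odd part under $x\mapsto-x$.

\begin{prop}
Assume {\rm(A)}, $\de^jh^o=O(|x|^{-1-\tau-j})$ for $j\le2$, and $|x|R_g^o\in L^1$. Then $z(\rho)$ converges to the ADM center of mass $\mathbf c=\frac1{2(n-1)\omega m}\int x\,\cR^o\,dx$.
\end{prop}

\begin{proof}
The integral converges because $\cR^o-R_g^o=O(|x|^{-3-2\tau})$. The divergence theorem turns it into the usual flux integral.

By symmetry $\lambda$ and $\lambda'$ vanish on even $k$. Integrating \eqref{dot} from the even part of $k_{0,\rho}$ gives $\lambda(0,\rho)=\lambda'(k_{0,\rho})+O(\rho^{-1-\tau(2-\alpha)})$. By \eqref{Ff} and dominated convergence, $\rho^{n-1}\lambda(0,\rho)\to-n(n-2)^2m\,\mathbf c$. Since $\rho^{n-2}\de_a\lambda\to n(n-2)^2m\,I$, we get $\rho a(\rho)\to\mathbf c$.
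\end{proof}

\section{Uniqueness of large critical capacitors}\label{s7}

In this section and the next we assume (A), and we decrease $\tau$ so that
\[
(n-2)/2<\tau<(n-1)/2 .
\]
Consider a sequence of connected critical capacitors $K\supset M_{r_0}$ with $r_0\to\infty$. To prove Theorem \ref{T2} we must show that a subsequence consists of sets $K_\rho$.

We may replace $M$ by $(\R^n,\delta+h)$. Put $\Omega=\R^n\setminus K$ and extend $u$ by $1$ on $K$. Let $\eps$ be the function $|x|^{-1/2}$ of the original coordinates, which we keep unchanged when we rescale. In every scaling,
\[
|h|+|x||\de h|+|x|^2|\mathrm{Ric}|\le C\eps\quad\text{and}\quad\eps\le r_0^{-1/2}\qquad\text{on }\overline\Omega .
\]

\subsection{Convergence to a ball}

\begin{lem}\label{grad}
Rescale so that $\Lambda=n-2$. Then $|\n u|\le\sqrt2\Lambda$, and the mean curvature of $\de K$ satisfies
\[
H(p)\ge n-1-C\eps(p)(1+|p|^{-1}).
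\]
\end{lem}

\begin{proof}
Let $P=|\n u|^2u^{-n/(n-2)}$ and $Q=P-\Lambda^2u$. Bochner's formula gives
\[
\Delta Q=2u^{-\frac n{n-2}}\Big(\Big|\n^2u-\frac{n\,du\otimes du-|\n u|^2g}{(n-2)u}\Big|^2+\mathrm{Ric}(\n u,\n u)\Big)\ge-C\eps|x|^{-2}P .
\]
We have $Q=0$ on $\de K$. Also $Q\to0$ at infinity, since $u\asymp|x|^{2-n}$ and $\n u=O(|x|^{1-n})$ there. As $\Delta\eps\le-c\eps|x|^{-2}$ on $\Omega$, the maximum principle gives $Q\le C\eps\sup P$. Hence $\sup P\le2\Lambda^2$ and $Q\le C\eps$.

Fix $p\in\de K$ and let $s=c_0\min(1,|p|)$. For small $c_0$, the function $v=1-u$ satisfies $v\le Cs\le1/2$ in $B_s(p)$. Choose $c_1>0$ with $c_1v/s\le1/2$ there, and put
\[
Q_1=\eps(p)\big(A|x-p|^2/s^2+A'(v/s-c_1v^2/s^2)\big).
\]
For large $A$ we have $Q\le Q_1$ on the boundary of $\Omega\cap B_s(p)$. At a positive interior maximum of $Q-Q_1$ we would have $Q>0$, and so $|\n v|\ge c$. Then
\[
\Delta(Q-Q_1)\ge\eps(p)s^{-2}(2c_1c^2A'-CA-C),
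\]
which is positive for large $A'$. This is impossible, so $Q\le Q_1$. Both vanish at $p$, whence $\de_\nu Q(p)\le C\eps(p)/s$.

Finally, $\de_\nu u=-\Lambda$ and $\n^2u(\nu,\nu)=\Lambda H$ on $\de K$. These give $\de_\nu Q=2\Lambda^2(n-1-H)$.
\end{proof}

For Lipschitz $\xi$ with sufficient decay, Green's formula reads
\begin{equation}\label{green}
\Lambda\int_{\de K}\xi\,dA=\int_\Omega\langle\n u,\n\xi\rangle\,dV .
\end{equation}
Taking for $\xi$ a cutoff function and using Lemma \ref{grad}, we obtain
\begin{equation}\label{area}
|\de K\cap B_r(0)|\le Cr^{n-1}\qquad(r>0).
\end{equation}

\begin{lem}\label{inr}
If $\Lambda=n-2$, the Euclidean inradius of $K$ is at least $1-o(1)$.
\end{lem}

\begin{proof}
Use \eqref{stress} with $X=x$. Then $\mathcal L_Xg=2g+x\cdot\de h$. In the original scale $x\cdot\de h$ is bounded and tends to $0$ at infinity, while $|K|\to\infty$. So $(n-2)\cC(K)=(n+o(1))\Lambda^2|K|$. Since $\cC(K)=\Lambda|\de K|$, we get
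\begin{equation}\label{poho}
|\de K|=(n+o(1))|K| .
\end{equation}
This also holds for the Euclidean measures, which we use in the rest of the proof. By the isoperimetric inequality $|\de K|\ge c$.

Suppose that the inradius is at most $1-\beta$, for a fixed $\beta>0$. We use the normal map as in \cite{MR}. Each point of $K$ lies at a distance $t\le1-\beta$ from a nearest point $p\in\de K$, and there the Euclidean principal curvatures satisfy $t\kappa_i\le1$. Put $J=\sum(1-t\kappa_i)$. Then $t|\kappa_i|\le1+J$, so
\[
t\Big|H-\sum\kappa_i\Big|\le C\eps(1+J)+C\eps/|p| .
\]
Lemma \ref{grad} and the inequality of the means give
\[
\prod(1-t\kappa_i)^{\frac1{n-1}}\le\frac J{n-1}\le1-t+o(1)+C\frac{\eps(p)}{|p|}.
\]
Summing \eqref{area} over dyadic annuli, we find $\int_{\de K}(\eps/|p|)^{n-1}\le Cr_0^{-(n-1)/2}\to0$. The area formula and Minkowski's inequality in $L^{n-1}(\de K\times[0,1-\beta])$ now give $n|K|\le(1-\beta^n+o(1))|\de K|$. This contradicts \eqref{poho}.
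\end{proof}

\begin{lem}\label{ball}
Let $\rho=(n-2)/\Lambda$, computed in the original scale. Then $\rho\to\infty$. After dividing lengths by $\rho$, there are points $a$ with $|a|\le1+o(1)$ such that
\[
B_{1-o(1)}(a)\subset K\subset B_{1+o(1)}(a),\qquad u(a+\cdot)\to U\ \text{ locally uniformly}.
\]
\end{lem}

\begin{proof}
Rescale first so that the inradius is $1$, and let $B_1(a)\subset K$ touch $\de K$ at $p$. By Lemma \ref{inr}, $\Lambda\ge n-2-o(1)$. For $L>0$ put $U_L=1-\frac L{n-2}(1-|x-a|^{2-n})$. We claim that
\begin{equation}\label{claim}
\liminf\ \min_{\de B_2(a)}(u-U_L)>0\quad\Longrightarrow\quad\limsup\Lambda\le L .
\end{equation}
To see this, let $\psi=A(|x|\eps+r_0^{-1/2}|x-a|^2)$. For large $A$ we have $\Delta_g\psi>|\Delta_gU_L|$ on $\Omega\cap B_2(a)$. The gradient and the oscillation of $\psi$ on this set are $o(1)$.

If $\Lambda\ge L+c$, the superharmonic function $u-U_L-\psi$ has negative $\nu$-derivative on $\de K\cap B_2(a)$. Its minimum over $\overline\Omega\cap\overline{B_2(a)}$ is therefore attained on $\de B_2(a)$. Since $u(p)=U_L(p)$, this contradicts the hypothesis of \eqref{claim}.

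Taking $L$ large in \eqref{claim} shows that $\Lambda$ is bounded. By Lemma \ref{grad}, $u(a+\cdot)$ converges locally uniformly to some $u_\infty\ge0$. The limit equals $1$ on $\B$, and it is superharmonic because $g\to\delta$ uniformly on $\Omega$. Hence $u_\infty\ge U$.

If $u_\infty\ne U$, then $u_\infty>U$ on $\de B_2$. Then \eqref{claim} applies with some $L<n-2$, a contradiction. So $u_\infty=U$, and \eqref{claim} gives $\Lambda\to n-2$. Since $u=1$ on the connected set $K$, we conclude that $K\subset B_{1+o(1)}(a)$. The remaining claims follow because $K$ contains the original ball $B_{r_0}(0)$.
\end{proof}

\subsection{An energy estimate}
We keep the scale $\Lambda=n-2$ and write $y=x-a$. The difficulty is that $|a|$ may tend to $1$. In that case $\de K$ passes close to the origin, where the derivatives of $h_\rho$ are large.

By the degree argument we may change $a$ by $o(1)$ so that
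\begin{equation}\label{orth}
\int_{2<|y|<3}u\,y\,dy=0 .
\end{equation}
Put
\[
W=|y|^{2-n},\qquad\phi=u-W,\qquad E=\int_\Omega|\n\phi|^2dV,\qquad q=\frac{2(n-1)}{n-2}.
\]
Barriers and interior estimates give $|\n u|\le C|y|^{1-n}$ uniformly. Thus $E\to0$.

By \eqref{green}, $\int_{\de K}|\xi|\le C\int_\Omega|\n\xi|$. So $\xi1_\Omega$ has total variation at most $C\int_\Omega|\n\xi|$. Take $\xi=|\phi|^q$ and apply the Sobolev inequality for functions of bounded variation, followed by H\"older's inequality. This gives
\begin{equation}\label{sob}
\|\phi\|_{L^{2n/(n-2)}(\Omega)}+\|\phi\|_{L^q(\de K)}\le C\sqrt E .
\end{equation}

\begin{lem}\label{energy}
$E=o(\rho^{2-n})$.
\end{lem}

\begin{proof}
Suppose that $E\ge c\rho^{2-n}$, so that $\rho^{-\tau}=o(\sqrt E)$. Let $Z=\n_gW$, and define $\vartheta$ on $\de K$ by $\langle Z,\nu\rangle=-|Z|\cos\vartheta$. On $\de K$ we have
\begin{equation}\label{bdry}
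\phi=(n-2+o(1))(|y|-1),\qquad\Lambda-|Z|=(n-1+o(1))\phi+O(|h_\rho|).
\end{equation}
In $\Omega$ we have $|\Delta_gW|\le C(|h_\rho||y|^{-n}+|\de h_\rho||y|^{1-n})$. By \eqref{hrho}, \eqref{area} and the range of $\tau$,
\begin{equation}\label{norms}
\begin{gathered}
\|h_\rho\|_{L^2(\de K)}+\|\Delta_gW\|_{L^{2n/(n+2)}(\Omega)}\le C\rho^{-\tau},\\
\|\de h_\rho\|_{L^2(\R^n)}+\|\Delta_gW\|_{L^2(\Omega)}\le C\rho^{\frac{2-n}2}.
\end{gathered}
\end{equation}

Let $X$ be $Z$ times a cutoff function that equals $1$ near $\de K$. Consider the Rellich field $\langle X,\n\phi\rangle\n\phi-\frac12|\n\phi|^2X$. Since $\n\phi$ is bounded, its divergence is at most
\[
C\big(|\n\phi|^2+|\n\phi|(|\de h_\rho|+|\Delta_gW|)\big)
\]
in absolute value. By \eqref{norms} this has integral $O(E)$. On $\de K$ the component of the field along $-\nu$ is
\[
|Z|\Big(\tfrac12(\Lambda-|Z|)^2\cos\vartheta-\Lambda|Z|(1-\cos\vartheta)\Big).
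\]
With \eqref{sob}, \eqref{bdry} and \eqref{norms}, the divergence theorem gives
\begin{equation}\label{tilt}
\int_{\de K}(1-\cos\vartheta)\,dA\le CE .
\end{equation}

Next, for a test function $\xi$,
\begin{equation}\label{weak}
\int_\Omega\langle\n\phi,\n\xi\rangle=\int_{\de K}\xi\big(\Lambda-|Z|+|Z|(1-\cos\vartheta)\big)+\int_\Omega\xi\,\Delta_gW .
\end{equation}
Take $\xi=\phi$, which tends to $0$ uniformly on $\de K$. We obtain $E\le C\int_{\de K}\phi^2+o(E)$.

The functions $\hat\phi=E^{-1/2}\phi1_\Omega$ are bounded in $L^{2n/(n-2)}$ and locally in $BV$. So they converge in $L^2_{\rm loc}$ to a function $\phi_\infty$. It lies in $\dot H^1(\R^n\setminus\B)$, and $1_\Omega\n\hat\phi$ converges weakly to its gradient there.

Since $\n u\to\n U$ boundedly almost everywhere, \eqref{green} shows that $\int_{\de K}\hat\phi^j\xi\to\int_\Ss\phi_\infty^j\xi$ for $j=1,2$ and $\xi\in C_c^\infty$. In particular $\phi_\infty\ne0$. Dividing \eqref{weak} by $\sqrt E$ and using \eqref{tilt}, we find
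\[
\int_{\R^n\setminus\B}\n\phi_\infty\cdot\n\xi=(n-1)\int_\Ss\phi_\infty\xi .
\]
Separation of variables gives $\phi_\infty=b\cdot y\,|y|^{-n}$ for some $b\in\R^n$. Then \eqref{orth} forces $b=0$, a contradiction.
\end{proof}

\subsection{Centering}

We use the following case of the flatness theorem of De Silva, Ferrari and Salsa \cite{DFS}. Let $v\ge0$ be a Lipschitz function on $\B$ that solves $\dv(A\n v)=\mathsf f$ in $\{v>0\}$, with $\langle A\n v,\n v\rangle=1$ on the free boundary. Assume that $A$ is Lipschitz and uniformly elliptic, and that $\mathsf f$ is bounded and continuous in $\{v>0\}$. If $\{x_n\le-\beta\}\subset\{v=0\}\subset\{x_n\le\beta\}$ in $\B$, with $\beta$ small, then the free boundary is a $C^{1,\gamma}$ graph in $B_{1/2}$. The threshold for $\beta$, the exponent $\gamma>0$ and the norm of the graph depend only on $n$ and the bounds just listed. We take $\alpha<\gamma$.

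\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{stress} with $X=\de_i$, we have $\int\langle T,\de_ih_\rho\rangle dV=0$. Let $\chi=1_K-1_{B_1(a)}$. Comparing $T$ with $T_0$ gives
\[
|\n F_\rho(a)|\le C\int\Big(|h_\rho|(1+|y|)^{2-2n}+|\n\phi|1_\Omega+|\chi|\Big)|\de h_\rho|\,dx .
\]
The first term contributes $O(\rho^{-2\tau})$, because $2\tau+1<n$. By \eqref{norms} the second contributes at most $C\sqrt E\rho^{(2-n)/2}$.

For the third, let $d(\theta)$ be the largest value of $||y|-1|$ at a point of $\de K$ on the ray from $a$ in direction $\theta$. On this ray $\chi$ is supported in $\{||y|-1|\le d(\theta)\}$. The area formula, \eqref{sob} and \eqref{bdry} give $\|d\|_{L^q(\Ss)}\le C\sqrt E$. By \eqref{hrho} and \eqref{ray}, on the support of $\chi$,
\[
|\de h_\rho|\le C\rho(1+\rho|\theta-\theta_0|)^{-1-\tau}.
\]
The exponent dual to $q$ is $q'=2(n-1)/n$, and $(1+\tau)q'>n-1$. So the right side has $L^{q'}(\Ss)$ norm at most $C\rho^{(2-n)/2}$. The third contribution is thus also at most $C\sqrt E\rho^{(2-n)/2}$.

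By Lemma \ref{energy}, $\rho^{n-2}\n F_\rho(a)\to0$. By Lemma \ref{mass}, $m\n f(a)\to0$. Since $a$ is bounded and $m\ne0$, we get $a\to0$.

Now $g\to\delta$ in $C^2$ near $\de K$. Apply the flatness theorem to $v=(1-u)/\Lambda$ with $A=g^{-1}$, in balls of a small fixed radius centered on the limiting sphere. By interpolation, $\de K$ has the form \eqref{graph} in the original scale, with $w\to0$ in $C^{1,\alpha}$. The degree argument lets us adjust $a$ and $\rho$ so that $w\perp\mathcal V$. Lemma \ref{LS} then gives $K=K_{a,\rho}$ and $\lambda(a,\rho)=0$. Proposition \ref{zero} gives $K=K_\rho$.
\end{proof}

\section{The leaves minimize capacity}\label{s8}

Let $m>0$. For $u\in\dot H^1(M)$ with $0\le u\le1$, put
\[
V(u)=|\{u=1\}|,\qquad\cE(u)=c_n^{-1}\big(nV(u)/\omega\big)^{\frac{2-n}n}\int|\n u|^2dV .
\]
We use the quantitative isocapacitary inequality \cite[Theorem 1.4]{DMM}: an open set $G\subset\R^n$ with $|G|=|\B|$ satisfies $\cC(G)-c_n\ge c\inf_a|G\,\triangle\,B_1(a)|^2$. We also use Proposition \ref{coer} and the vector field $\zeta$ defined before it.

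\begin{lem}\label{center}
Consider a sequence of functions $u$ as above, with $V(u)=|M_r|$, $r\to\infty$ and $\int|\n u|^2\le\cC(M_r)$. Then $|\{u=1\}\,\triangle\,M_r|=o(r^n)$ and
\[
\cE(u)=1-\tfrac{n-1}2\,m\,r^{2-n}+o(r^{2-n}).
\]
\end{lem}

\begin{proof}
We have $\sqrt{\det g}\,g^{-1}=I+\frac12(\tr h)I-h+O(|h|^2)$. By the definition of $T_0$,
\begin{equation}\label{first}
\int_{|y|>1}\Big(\tfrac12\tr h_\rho|\n U|^2-h_\rho(\n U,\n U)\Big)-\frac{(n-2)^2}2\int_{|y|<1}\tr h_\rho=-F_\rho(a),
\end{equation}
where $h_\rho$ is evaluated at $a+y$. Testing $\cC(M_r)$ with $U(x/r)$ therefore gives
\begin{equation}\label{upper}
\cE(u)\le1-F_r(0)/c_n+O(r^{-2\tau}).
\end{equation}

\emph{Step 1: transfer to $\R^n$.} Let $R=r^{1/n}$ and $A=\{\sqrt R\le|x|\le R\}$. Let $\bar u$ be the mean of $u$ on the shell $\{R/2\le|x|\le R\}$. Hardy's inequality
\[
\int_A(u-\bar u)^2|x|^{-2}\le C\int_A|\n u|^2
\]
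holds with $C=C(n)$. To see it, apply the divergence theorem to $\xi^2(u-\bar u)^2x/|x|^2$, where $\xi$ cuts off across the shell. The inner boundary term has a favorable sign, and the Poincar\'e inequality controls the shell.

Define $\tilde u$ on $\R^n$ to be $\bar u$ inside $A$, to be $u$ outside $A$, and to be $\bar u+(u-\bar u)\log(|x|/\sqrt R)/\log\sqrt R$ on $A$. Then
\[
\int_{B_R}|\n\tilde u|^2dx\le(1+o(1))\int_{M_R}|\n u|^2dV .
\]
Divide lengths by the Euclidean volume radius $\rho$ of $K=\{\tilde u=1\}$. Then $\rho/r\to1$ and $|K|=|\B|$. The ball $B_R$ becomes a core of volume $O(\rho^{1-n})=O(\rho^{-2\tau})$. In the new scale,
\begin{equation}\label{transfer}
\int|\n u|^2dV\ge\int(I+b)(\n\tilde u,\n\tilde u)\,dx,\qquad V(u)\le|\B|+\tfrac12\int_K\tr h_\rho+C\rho^{-2\tau}.
\end{equation}
Here $\|b\|_\infty\to0$, and $b=\frac12(\tr h_\rho)I-h_\rho+O(|h_\rho|^2)$ outside the core.

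\emph{Step 2: Euclidean stability.} By \eqref{upper} and \eqref{transfer}, $D:=\int|\n\tilde u|^2dx-c_n\le o(1)$. Apply the inequality of \cite{DMM} to the sets $\{u'>1-o(1)\}$, where $u'\in C_c^\infty$ approximates $\tilde u$. We find points $a$ such that $\chi=1_K-1_{B_1(a)}$ tends to $0$ in $L^1$. We do not assume that $a$ is bounded.

Write $y=x-a$. By the degree argument we may assume that $\int\chi\,\zeta(y)\,dx=0$. Proposition \ref{coer}, applied in $\R^n$, gives
\begin{equation}\label{Dchi}
\int|\chi|\min(1,||y|-1|)\le CD .
\end{equation}
Let $Z$ be a smooth vector field equal to $\n|y|^{2-n}$ for $|y|\ge1/2$, and let $Y=\n\tilde u-Z1_{K^c}$. Expanding the square, and using $\int\chi=0$, we obtain
\[
\int|Y|^2=D-\int\chi\big(|Z|^2-(n-2)^2\big)-2\int_{|y|<1/2}(1-\tilde u)\dv Z\le CD .
\]
The last inequality follows from \eqref{Dchi}, because $1-\tilde u\le|\chi|$ on $\{|y|<1/2\}$.

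We claim also that $\int|\chi||x|^{-\tau}\le C\sqrt D$. The part of $\{\chi\neq0\}$ where $||y|-1|\ge1/2$ has measure at most $CD$. It contributes at most $CD^{1-\tau/n}\le C\sqrt D$. On each ray from $a$ we have $(\int|\chi|\,ds)^2\le4\int|\chi||s-1|\,ds$. So the remaining part is bounded by \eqref{Dchi}, \eqref{ray} and the Cauchy--Schwarz inequality on $\Ss$, since $2\tau<n-1$.

\emph{Step 3: comparison.} We have
\[
b(\n\tilde u,\n\tilde u)-b(\n U,\n U)=b(Y,Y)+2b(Y,Z)1_{K^c}-\chi\,b(Z,Z),
\]
and $\|bZ\|_{L^2}\le C\rho^{-\tau}$ uniformly in $a$. By Step 2, replacing $\tilde u$ by $U$ and $K$ by $B_1(a)$ in the terms of \eqref{transfer} that involve $b$ or $h_\rho$ causes an error of at most
\[
o(D)+C\rho^{-\tau}\sqrt D+C\rho^{-2\tau}.
\]
The excess $D$ in the energy absorbs the first two terms, up to $C\rho^{-2\tau}$. With \eqref{first} this yields
\[
\cE(u)\ge1-F_\rho(a)/c_n-C\rho^{-2\tau}.
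\]
Compare this with \eqref{upper}. Since $2\tau>n-2$, Lemma \ref{mass} gives $mf(a)\ge mf(0)-o(1)$. Hence $a\to0$. Both assertions follow, because $f(0)=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take a sequence as in Lemma \ref{center}. By that lemma and the degree argument, there are $a\to0$ and $\rho$ with $\rho/r\to1$ such that $\chi=1_{\{u=1\}}-1_{K_{a,\rho}}$ satisfies
\[
\int\chi\,dV=0,\qquad\int\chi\,\zeta(x/\rho-a)\,dV=0 .
\]
In view of \eqref{red} and \eqref{C2}, Proposition \ref{coer} applies after rescaling. It gives $\int|\n u|^2\ge\cC(K_{a,\rho})$, with equality only if $\chi=0$ almost everywhere.

Now minimize $\cC(K_{a,\rho})$ over all $|a|\le1/4$ and $\rho$ with $|K_{a,\rho}|=V(u)$. A variation of the parameters has normal velocity
\[
\dot\rho(1+a\cdot\theta)+\rho\,\dot a\cdot\theta+O(\rho^{-\tau})(|\dot\rho|+\rho|\dot a|).
\]
So the constraint determines $\rho$ as a function of $a$, with $\dot\rho=O(\rho^{1-\tau}|\dot a|)$. By \eqref{had} and \eqref{red}, along the constraint,
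\begin{equation}\label{Cdot}
\dot\cC=\frac\omega n\rho^{n-2}\big(\lambda\cdot\dot a+O(\rho^{-\tau}|\lambda||\dot a|)\big).
\end{equation}
Thus $\dot a=-\lambda$ strictly decreases $\cC$ unless $\lambda=0$. On $\{|a|=1/4\}$ this direction points inward, by \eqref{linf} and $m>0$. The minimum is therefore attained only where $\lambda=0$. This is the unique member $K^V$ of the family $(K_\rho)$ with volume $V=V(u)$.

We have shown the following for large $V(u)$: if $\int|\n u|^2\le\cC(M_r)$, then $\int|\n u|^2\ge\cC(K^V)$, with equality only if $\{u=1\}=K^V$ almost everywhere. The potential of $M_r$ is such a function, so $\cC(K^V)\le\cC(M_r)$. Hence the conclusion holds for every $u$ with $V(u)$ large. Lemma \ref{center}, applied to the potential of $K^V$, gives \eqref{profile}.

Finally let $u$ be the potential of a compact set $K$ with $|K|=|K_\rho|$. Then $V(u)\ge|K|$. Capacity increases strictly along the foliation, so $\cC(K)\ge\cC(K_\rho)$. If equality holds, then $K=K_\rho$ almost everywhere. Since $K$ is closed, $K\supset K_\rho$, and the two potentials agree. Thus $u<1$ on $K\setminus K_\rho$, so this set has capacity zero.
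\end{proof}

\begin{rmk}\label{neg}
If $m<0$, then \eqref{linf} and \eqref{Cdot} show that $K_\rho$ strictly \emph{maximizes} capacity among the sets $K_{a,\rho'}$, $|a|\le1/4$, of the same volume.
\end{rmk}

\appendix
\section{Variational setting}\label{app}

If the boundary of a smooth domain $K$ with potential $u$ moves with outward normal velocity $\xi$, Hadamard's classical formula states that
\begin{equation}\label{had}
\dot\cC=\int_{\de K}|\n u|^2\xi\,dA .
\end{equation}
This explains \eqref{odp}. We now prove a second order inequality which requires no regularity of the competitor. Fix $\zeta(y)=\eta(|y|)\,y/|y|$, where $\eta$ is a smooth cutoff supported in $(1/2,2)$ and equal to $1$ on $[3/4,3/2]$.

\begin{prop}\label{coer}
Consider a sequence of manifolds, each the union of a compact piece and the end $\{|y|\ge1/2\}$. Suppose that their metrics converge to $\delta$ uniformly on the end and locally in $C^2$. Let $K_*$ be the regions bounded by smooth graphs converging to $\Ss$ in $C^{2,\alpha}$. Suppose that their potentials $W$ satisfy
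\[
|\n W|^2=G:=\Lambda^2+\lambda\cdot\zeta\ \text{ on }\de K_*,\qquad\Lambda\to n-2,\quad\lambda\to0 .
\]
Let $u\in\dot H^1$ with $0\le u\le1$, and put $\chi=1_{\{u=1\}}-1_{K_*}$. Assume that
\[
\int|\chi|\to0,\qquad\int\chi=0,\qquad\int\chi\,\zeta=0,\qquad\limsup\int|\n u|^2\le c_n .
\]
Then, with $c=c(n)>0$, all late terms of the sequence satisfy
\[
D:=\int|\n u|^2-\cC(K_*)\ \ge\ c\int|\chi|\min\big(1,\operatorname{dist}(\cdot,\de K_*)\big).
\]
\end{prop}

\begin{proof}
Any weak limit of $u$ on the end equals $1$ on $\{1/2<|y|<1\}$ and has energy at most $c_n$. Hence $\n u\to\n U$ strongly in $L^2$ there. Put $v=1-u$ and $\Omega=\{v>0\}$. We fix a small $\beta>0$; constants $C$ will not depend on it.

\emph{Step 1: coordinates.} Extend $W$ from the exterior across $\de K_*$, so that it converges to $|y|^{2-n}$ in $C^2$ near $\Ss$. Label its gradient lines by $\theta\in\de K_*\cong\Ss$, and let $d\mu=|\n W|\,dA=(n-2+o(1))\,d\theta$. With $s=1-W$ we have $|\n W|^2dV=\varpi\,ds\,d\mu$. Here $\varpi=1$ for $s\ge0$, and $\de_s\log\varpi=\Delta s/|\n s|^2\to0$. Put $t=\int_0^sds/\varpi$. Then
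\[
|\n v|^2dV\ge v_t^2\,dt\,d\mu,\qquad G\,dV=q\,dt\,d\mu,\qquad q=G\varpi^2/|\n W|^2 .
\]
We have $q=1$ at $t=0$, and $q\to(1-t)^{-2\kappa}$ together with its $t$-derivative, where $\kappa=\frac{n-1}{n-2}$. So on the layer $\{-9\beta\le t\le\beta\}$ we have $\de_tq=2\kappa+O(\beta)$ and $0.9\le q\le1.1$. We write $\{t>\beta\}$ and $\{t<-9\beta\}$ for the whole regions outside and inside the layer.

\emph{Step 2: the exterior.} Let
\[
E=\int_{t>\beta}|\n(u-W)|^2\to0,\qquad p(\theta)=v(\beta,\theta)-\beta .
\]
On $\{t=\beta\}$ we have $u-W=-p$. Since $W$ is harmonic,
\[
\int_{t>\beta}(|\n u|^2-|\n W|^2)=E-2\int p\,d\mu .
\]
On $\{u=1\}\cap\{t>\beta\}$ we have $u-W\ge\beta$. By the Sobolev inequality this set has measure $o(E)$. By the trace inequality, $\int_{|p|>\beta}|p|\,d\mu=o(E)$.

A decaying harmonic function outside $\B$ with boundary values of degree $l$ has energy $n-2+l$ times their squared $L^2$ norm. Therefore, with $Y_0=1$ and $Y_i=\theta_i$,
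\begin{equation}\label{gap}
\int p^2d\mu\le\Big(\frac{n-2}n+C\beta\Big)E+C\sum_{i=0}^n\Big(\int pY_i\,d\mu\Big)^2,\qquad\int p^2d\mu\le CE .
\end{equation}

\emph{Step 3: the layer.} The constraints give $\int G\chi=0$. Subtracting this from $D$, we find
\begin{gather*}
D\ge E-o(E)+\int_{\Omega\cap\{t<-9\beta\}}G+\int e\,d\mu,\\
e=\int_{-9\beta}^\beta(v_t^2+q1_\Omega)\,dt-\int_0^\beta(1+q)\,dt-2p .
\end{gather*}
On almost every gradient line $v$ is absolutely continuous. Let $A$ be the set of lines on which $v$ has a zero in the layer, and let $A'$ be its complement. On $A'$,
\[
e\ge6\beta-2p\ge\beta-2|p|1_{|p|>\beta}.
\]
On a line in $A$, let $t=-d$ be the last zero of $v$, and let $\ell$ be the length of $\Omega\cap[-9\beta,-d]$. Put $J=\int_{-d}^\beta(v_t-1)^2dt$. Since $\int_{-d}^\beta(v_t-1)\,dt=p-d$, we get
\begin{gather}
(p-d)^2\le10\beta J,\label{pd}\\
e\ge J+\frac\ell2-\int_{-d}^0(1-q)\,dt\ge J+\frac\ell2-(\kappa+C\beta)d^2 .\notag
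\end{gather}
Define
\[
X=E+\int_{\Omega\cap\{t<-9\beta\}}G+\beta\mu(A')+\int_A\Big(J+\frac\ell2\Big)d\mu .
\]
We have shown that
\begin{equation}\label{DX}
D\ge X-o(X)-(\kappa+C\beta)\int_Ad^2\,d\mu .
\end{equation}

Moreover $X\to0$. Indeed, $\int|\chi|\to0$ and the strong convergence of $\n u$ handle every term except $\ell$. Then \eqref{gap} and \eqref{pd} give $\int_Ad^2\le CX$, and in fact $\int_Ad^2\le C(E+\int_AJ)\to0$. Finally $\ell\le|d|+\int|\chi|\,dt$.

\emph{Step 4: the constraints.} On a line in $A$ we have $\int\chi\,dt=-d-\ell$ and $\int|\chi|\,dt\le|d|+\ell$. The lines in $A'$ and the complement of the layer contribute at most $CX$ to $\int|\chi|$. The two constraints on $\chi$ thus imply
\[
\Big|\int_Ad\,Y_i\,d\mu\Big|\le C\beta\|d\|_{L^2(A)}+CX .
\]
Also $\int_{A'}|p|\,d\mu\le\mu(A')^{1/2}\|p\|_{L^2}\le C\beta^{-1/2}X$. With \eqref{pd} and $X\to0$, we obtain $|\int pY_i\,d\mu|\le C\sqrt{\beta X}$ for late terms. By \eqref{gap} and \eqref{pd},
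\[
\int_Ad^2\,d\mu\le(1+\sqrt\beta)\int p^2d\mu+C\sqrt\beta\int_AJ\,d\mu\le\Big(\frac{n-2}n+C\sqrt\beta\Big)X .
\]
Since $\kappa\,\frac{n-2}n=1-\frac1n$, \eqref{DX} gives $D\ge X/(2n)$ when $\beta=\beta(n)$ is small.

On lines in $A$ we have $\int|\chi||t|\,dt\le d^2+\ell$. So the right side of the asserted inequality is bounded by a multiple of $X$, and the proof is complete.
\end{proof}

\end{document}
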